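\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Robust Transitivity without Domination in Hamiltonian Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
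In the $C^1$ topology, robust transitivity forces a dominated splitting. Nassiri and Pujals asked whether $C^r$ robustly mixing sets of symplectic diffeomorphisms are likewise partially hyperbolic. We show that the answer is negative when $r$ is large or infinite. In every even dimension at least four we construct open sets of symplectic diffeomorphisms having an isolated, topologically mixing set with no dominated splitting.

For flows the phenomenon is global. With three or more degrees of freedom, there are open sets of Hamiltonians with a whole energy surface on which the flow is Bernoulli, has non-zero Lyapunov exponents and only hyperbolic closed orbits, and yet admits no dominated splitting. The proofs confine the failure of hyperbolicity to invariant tori which KAM theory makes rigid.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

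KAM theory is usually regarded as an obstacle to transitivity. Its invariant tori survive all sufficiently smooth small perturbations, and when they have codimension one they divide the phase space. The aim of this paper is to show that the same persistence can \emph{protect} transitivity, in systems which lack the weak hyperbolicity expected to be necessary for it.

In the $C^1$ topology this necessity is a theorem. Robustly transitive diffeomorphisms and isolated sets have a dominated splitting \cite{DPU,BDP}, and robustly transitive symplectic diffeomorphisms are partially hyperbolic \cite{HT,SX}. There are related results for stable ergodicity \cite{BFP}, for the periodic points of non-Anosov systems \cite{Ne}, and for Lyapunov exponents \cite{Bo}. The reason is the same in all of them. Along an orbit segment where domination fails, a small perturbation can turn an expanded direction into a contracted one.

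Much less is known in the $C^r$ topology. Nassiri and Pujals \cite{NP} adapted the blenders of \cite{BD} to symplectic dynamics and constructed large $C^r$ robustly mixing sets, all of them partially hyperbolic; see \cite{Pa1,Pa2} for recent work in that direction. They expected partial hyperbolicity to be unavoidable, and posed this as \cite[Problem 6.2]{NP}: must a set which is robustly topologically mixing in $\Diff^r_\omega(M)$ be partially hyperbolic?

Several constructions are known in which higher smoothness is essential for robustness. The stably ergodic diffeomorphisms of \cite{RH} and \cite{BC,O} are still partially hyperbolic. The non-dominated examples of \cite{ACS} are not invertible, and those of \cite{AP} live on surfaces with boundary. The closest to our work are Herman's counterexamples to the closing lemma \cite{He,Y}. They are Hamiltonian flows which remain conjugate to Diophantine linear flows under perturbation. These flows are robustly transitive without domination, but they are not mixing, have zero entropy and have no closed orbits. We place Herman's tori inside an otherwise hyperbolic system.

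\subsection{Preliminaries and definitions}

We write $\Diff^r_\omega(M)$ for the space of all $C^r$ symplectic diffeomorphisms of a closed symplectic manifold $(M,\omega)$. The vector field of a Hamiltonian $H$ is defined by $i_X\omega=dH$. An \emph{energy surface} is a connected component of a level set of $H$, without critical points. It carries the invariant Liouville probability measure.

A compact invariant set is \emph{isolated} if it is the maximal invariant set of one of its neighborhoods. As in \cite{NP}, a set is \emph{robustly strictly topologically mixing} if it has a continuation, continuous in the Hausdorff topology, on which every nearby system restricts to a topologically mixing one.

\begin{definition}
Let $F$ be an automorphism of a vector bundle over a compact set. A \emph{dominated splitting} is a continuous invariant decomposition $E_1\oplus E_2$ into non-zero subbundles such that, for some $m\ge1$,
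\[
\|F^mv_2\|\le\tfrac12\|F^mv_1\|
\]
for all unit vectors $v_1\in E_1$, $v_2\in E_2$ at the same point. Its \emph{index} is $\dim E_1$. For a diffeomorphism, $F$ is the derivative. For the flow of $X$ on an energy surface $Y$, it is the map induced on $TY/\RR X$ by the time one map.
\end{definition}

Every partially hyperbolic set has a dominated splitting.

\subsection{Robustly mixing sets for symplectic diffeomorphisms}

The first result answers the question of Nassiri and Pujals negatively, even for isolated sets.

\begin{maintheorem}\label{thmA}
Let $n\ge2$. There exist a closed symplectic manifold $M$ of dimension $2n$, a compact set $V\subset M$ and an integer $r_0$ with the following property. For every $r_0\le r\le\infty$ there is a non-empty open set $\cU\subset\Diff^r_\omega(M)$ such that, for all $g\in\cU$, the set $\Gamma_g=\bigcap_{m\in\ZZ}g^m(V)$ satisfies:
\begin{enumerate}
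\item $\Gamma_g$ lies in the interior of $V$ and depends continuously on $g$;
\item $g|_{\Gamma_g}$ is topologically mixing, and the transverse homoclinic points of a hyperbolic fixed point are dense in $\Gamma_g$;
\item every periodic point in $\Gamma_g$ is hyperbolic;
\item $\Gamma_g$ has no dominated splitting.
\end{enumerate}
\end{maintheorem}

No restriction is placed on the flux of the perturbations. The set $\Gamma_g$ is the continuation of the product of a horseshoe with the torus $\TT^{2n-2}$.

\subsection{Robustly mixing energy surfaces}

For flows, the set can be an entire energy surface, and topological mixing can be strengthened to the Bernoulli property.

\begin{maintheorem}\label{thmB}
Let $n\ge3$. There exist a closed symplectic manifold $M$ of dimension $2n$, an open set $W\subset M$ and an integer $r_0$ with the following property. For every $r_0\le r\le\infty$ there is a non-empty open set $\cH\subset C^r(M)$ such that, for all $H\in\cH$, the set $H^{-1}(0)\cap W$ is a compact energy surface on which:
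\begin{enumerate}
\item the flow is Bernoulli for the Liouville measure, and in particular topologically mixing;
\item the Lyapunov exponents transverse to the flow are non-zero almost everywhere, and every closed orbit is hyperbolic;
\item there is no dominated splitting.
\end{enumerate}
\end{maintheorem}

Thus neither robust mixing, nor stable ergodicity, nor robust non-uniform hyperbolicity forces any domination for smooth Hamiltonian flows. We know of no earlier open set of Hamiltonians with properties (1) and (3), or (2) and (3).

The theorems have three limitations. The number $r$ must be large. The symplectic forms have irrational periods. And we do not obtain a \emph{diffeomorphism} without domination which is robustly transitive on a whole closed manifold. We return to these points in Section \ref{s:remarks}.

\subsection{Heuristic model}

Consider a skew product over a horseshoe with two symbols and with fiber a torus. Over the symbol $1$ the fiber map is a hyperbolic automorphism. Over the symbol $0$ it is a Diophantine translation. The system is hyperbolic except on one invariant torus $N$, which lies over the fixed point $\dots000\dots$.

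Orbits stay near $N$ for arbitrarily long times. During such a stay a $C^1$ small perturbation can rotate the unstable direction of the fiber onto the stable one. A $C^r$ small perturbation cannot. The torus persists because it is normally hyperbolic, and its rotation vector is fixed by the cohomology class of the symplectic form. By Herman's argument the map on it remains conjugate to the same translation. Hence the rotation accumulated during a stay is small, however long the stay, and invariant cones survive.

This torus already excludes all dominated splittings except those with a one-dimensional bundle. A periodic orbit with non-real eigenvalues excludes the remaining ones.

For a global example the horseshoe has to be replaced by an Anosov flow whose orbits, with finitely many exceptions, cross a transverse surface. Such flows were discovered by Bonatti and Langevin \cite{BL}; see also \cite{Ba}. We realize one of them on an energy surface near a separatrix. Our use of quadratic forms and cones comes from Lewowicz \cite{Le} and Wojtkowski \cite{W}, and the argument for ergodicity follows the scheme of Katok and Burns \cite{KB}.

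Section \ref{s:models} describes the two unperturbed systems. Section \ref{s:rigid} proves the rigidity of their neutral tori, and Section \ref{s:cones} deduces the persistence of cones and the absence of domination. The main theorems are proved in Section \ref{s:proofs}.

\section{The models}\label{s:models}

Let $\TT=\RR/2\pi\ZZ$ and fix $k\ge1$. Put
\[
B=\begin{pmatrix}6&1\\-1&0\end{pmatrix},\qquad A=B\oplus\dots\oplus B\quad(k\text{ times}),\qquad\lambda=3+2\sqrt2 .
\]
The matrix $A$ preserves the standard symplectic form $\sigma$ of $\RR^{2k}$. It has two eigenspaces of dimension $k$, with eigenvalues $\lambda$ and $\lambda^{-1}$. We write $y=y^++y^-$ accordingly, and use a Euclidean norm for which the eigenspaces are orthogonal.

Fix a Diophantine vector $\alpha\in\RR^{2k}$. This means that, for some $\gamma>0$ and $p>0$, we have $|j_0+j\cdot\alpha|\ge\gamma|j|^{-p}$ for all $j_0\in\ZZ$ and $0\ne j\in\ZZ^{2k}$. The letters $c$ and $C$ denote positive constants which may change from line to line.

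\subsection{The discrete model}\label{ss:discrete}

Let $S$ be a closed surface of genus two with an area form $\omega_S$, and let $a_1,b_1,a_2,b_2$ be standard generators of $\pi_1(S)$. Let $M\to S$ be the flat $\TT^{2k}$-bundle whose holonomy is the translation by $2\pi\alpha$ along $a_1$, is $A$ along $a_2$, and is trivial along $b_1,b_2$. It is symplectic for $\omega=\omega_S+\sigma$. Every loop in a fiber is homologous to its image under $A$, and $A-I$ is invertible. Therefore
\begin{equation}\label{e:null}
\text{every loop in a fiber vanishes in }H_1(M;\RR).
\end{equation}

Take the area of $S$ large, and choose a chart $(u,s)\in[-2,2]^2$ with $\omega_S=du\wedge ds$ and a flat trivialization over it. Let
\[
R_0=[-\tfrac15,\tfrac15]\times[-1,1],\qquad R_1=[\tfrac3{10},\tfrac7{10}]\times[-1,1],\qquad V=(R_0\cup R_1)\times\TT^{2k}.
\]
An isotopy of area preserving embeddings of two disjoint discs extends to a Hamiltonian isotopy of $S$. Choose one which carries $R_0$ around $a_1$ and $R_1$ around $a_2$, and ends at the affine maps below. Its horizontal lift is a Hamiltonian isotopy of $M$, whose time one map satisfies
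\begin{equation}\label{e:f}
f(u,s,y)=
\begin{cases}
(\lambda u,\ \lambda^{-1}s,\ y+2\pi\alpha)&\text{near }R_0\times\TT^{2k},\\
(\lambda(u-\tfrac12),\ \lambda^{-1}s+\tfrac12,\ Ay)&\text{near }R_1\times\TT^{2k}.
\end{cases}
\end{equation}
Since $\lambda>5$, the maximal invariant set of $V$ is the product of a horseshoe with $\TT^{2k}$ and lies in the interior of $V$. Let $N=\{u=s=0\}$, and let $P$ be the fixed point over $R_1$ with $y=0$.

We set $\cE=TM$ and $F=Df$. Over the chart we write $\cE=\cE_b\oplus\cE_f$, where the base part $\cE_b$ is spanned by $\partial_u,\partial_s$ and the fiber part $\cE_f$ is tangent to the tori.

\subsection{The continuous model}\label{ss:continuous}

Let $G=us$ on the cross $\{(u,s)\in[-1,1]^2:|us|\le\frac23\}$. Attach to the cross two bands $[-1,1]\times[-\frac23,\frac23]$ with coordinates $(t,G)$. One leads from the side $u=1$ to the side $s=-1$, and the other from $u=-1$ to $s=1$. We attach them by flow boxes, so that $u\partial_u-s\partial_s$ continues as $\partial_t$ and $du\wedge ds$ continues as $dt\wedge dG$. The result is a surface $\Pi$ with an area form $\omega_\Pi$.

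Cut $\Pi$ along the two segments $t=0$, and multiply by $\TT^2\times\TT^{2k}$, with coordinates $x=(\theta,\eta)$ and $y$. Reglue so that $(x,y)$ is replaced by $(Bx,Ay)$ on crossing a cut with $t$ increasing. This gives a flat bundle over $\Pi$.

Define a linear map $\Xi:\RR^2\to\RR^{2k}$ by $\Xi e_2=\alpha$ and $\Xi Be_2=A\alpha$, where $e_2=(0,1)$. Since $A$ and $B$ satisfy the same quadratic equation, $\Xi B=A\Xi$. So the closed $\RR^{2k}$-valued form
\[
\zeta=dy-\Xi\,dx
\]
is multiplied by $A$ across the cuts, and
\[
\omega=\omega_\Pi+\frac1{2K}\bigl(d\theta\wedge d\eta+\zeta^*\sigma\bigr),\qquad K=\frac{12}{1+\log2},
\]
is a symplectic form on the bundle.

Let $\chi=1$ on the cross. On the bands let $\chi$ be a smooth even function of $t$ with values in $[0,1]$, equal to $1$ near $t=\pm1$ and to $0$ near $t=0$, with $\int_{-1}^1\chi\,dt=1$. Put
\[
H=G-\tfrac12\chi\sin\theta .
\]
The double of $\Pi$ is a closed surface which retracts onto $\Pi$, so the flat bundle extends over it. Extending also the area form and $H$, we get a Hamiltonian on a closed symplectic manifold $M$ of dimension $2k+4$.

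Let $Y$ be the zero level of $H$ over $\Pi$. It is compact and regular, and it lies over the interior of $\Pi$ because $|G|\le\frac12$ on it. It is connected, since the surface $2us=\sin\theta$ is connected. The Hamiltonian vector field $X$ satisfies
\begin{equation}\label{e:X}
\dot\theta=0,\qquad\dot\eta=K\chi\cos\theta,\qquad\dot y=\dot\eta\,\alpha,
\end{equation}
together with $\dot u=u$, $\dot s=-s$ in the cross and $\dot t=1$ in the bands. In particular $\zeta(X)=0$. We denote by $f$ the time one map of $X$ on $Y$.

The set $N=Y\cap\{u=s=0\}$ consists of two tori $N_\pm=\{\cos\theta=\pm1\}$, with coordinates $(\eta,y)\in\TT^{2k+1}$. On them $X=\pm K(1,\alpha)$. The arc $u=s=(\frac12\sin\theta)^{1/2}$, $0\le\theta\le\pi$, gives a homotopy between the two parametrized tori. Hence
\begin{equation}\label{e:opposite}
\text{the flows on $N_+$ and $N_-$ have opposite asymptotic cycles in }H_1(Y;\RR).
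\end{equation}

Forgetting $y$, we obtain a Hamiltonian flow on a closed three-manifold $Y_0$.

\begin{lemma}\label{l:anosov}
The linearized flow on $TY_0/\RR X$ is uniformly hyperbolic.
\end{lemma}

\begin{proof}
The flow preserves a volume, so it is chain recurrent. Over a compact chain recurrent base, a linear flow without non-zero bounded orbits is uniformly hyperbolic \cite{Se}. We verify that there are no such orbits.

The cuts divide an orbit into \emph{passages}, during each of which $\theta$ is constant. If $\sin\theta\ne0$, the passage spends the time $\log(2/|\sin\theta|)$ in the cross and runs through two half-bands. It therefore adds to $\eta$ the quantity
\[
\tau(\theta)=K\cos\theta\,\Bigl(1+\log\frac2{|\sin\theta|}\Bigr).
\]
With $\rho=|\sin\theta|$ we have $|\tau'|=K\bigl(\rho\log(2/\rho)+1/\rho\bigr)$. This is a decreasing function of $\rho\in(0,1]$, so $|\tau'|\ge K(1+\log2)=12$. The derivative of a passage followed by the regluing is
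\begin{equation}\label{e:return}
\begin{pmatrix}6+\tau'(\theta)&1\\-1&0\end{pmatrix},\qquad\text{where }|6+\tau'(\theta)|\ge6 .
\end{equation}
If $\sin\theta=0$, the passage is infinite. It is either one of the two hyperbolic closed orbits $u=s=0$, or it converges to one of them along $u=0$ or $s=0$.

Take a normal vector with bounded orbit. Over the two closed orbits it vanishes. Over any other orbit, let $\delta_i$ be the value of $d\theta$ on it during the $i$-th passage. If there is a last passage, boundedness forces $du$ to vanish on the vector. Since $u=0$ and $2us=\sin\theta$, this gives $\delta_i=0$ for that passage. The same holds for a first passage. For all other passages, \eqref{e:return} gives
\[
6|\delta_i|\le|\delta_{i-1}|+|\delta_{i+1}|.
\]
Hence the bounded sequence $(\delta_i)$ is zero. At the beginning of the $i$-th passage the vector equals $(\delta_i,-\delta_{i-1})$, so it is zero too.
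\end{proof}

Let $\cE_f\subset TY$ be the tangent bundle of the $y$-tori. Let $\cE_b$ be a smooth complement of $X$ in $TY\cap\ker\zeta$ which is spanned by $\partial_u,\partial_s$ along $N$. Put $\cE=\cE_b\oplus\cE_f$, and let $F:\cE\to\cE$ be $Df$ followed by the projection along $X$. Then $F$ preserves both summands. On $\cE_b$ it is the hyperbolic cocycle of Lemma \ref{l:anosov}. On $\cE_f$ it is multiplication by $A$ each time a cut is crossed.

There is a distinguished closed orbit, which we again call $P$. It starts at a cut with $x=(\frac\pi2,-\frac\pi2)$ and $y=0$. By \eqref{e:X}, $x$ and $y$ are constant during the passage, and both are fixed by the regluing. As $us>0$ in the cross, the orbit uses the two bands alternately and closes after two passages. Since $\tau'(\frac\pi2)=-12$, the matrix \eqref{e:return} has eigenvalues $-\lambda^{\pm1}$ there. So the derivative of the return map of $P$ is diagonalizable with eigenvalues $\lambda^{\pm2}$.

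\subsection{Common features}\label{ss:common}

We now treat the two models together. In the discrete model, all statements concern points of $V$.

Each component of $N$ has a neighborhood with coordinates $(u,s,w)$, where $w$ ranges over a torus. The set $N$ is normally hyperbolic and $f$ is a translation on each component. Let $d(z)$ be the minimum of $1$ and the distance from $z$ to $N$. Near $N$ it is comparable to $|u|+|s|$.

Split $\cE_b=\cE_b^+\oplus\cE_b^-$ into its unstable and stable lines. Give it a continuous norm for which $F$ expands the first and contracts the second at every step; in the discrete model, take the Euclidean norm. Split $\cE_f$ by the eigenspaces of $A$, and put $\cE^\pm=\cE_b^\pm\oplus\cE_f^\pm$. These bundles are $F$-invariant and have dimension $k+1$.

Define
\[
\varphi=\tfrac1{10}(|u|-|s|)
\]
over the chart in the discrete model, and over the cross in the continuous one. In the latter, extend $\varphi$ to the half-bands so that it is affine along each orbit segment, equals $\frac12\log\lambda$ just before a cut, and equals $-\frac12\log\lambda$ just after it. For $v=v^++v^-$ in $\cE_z$ set
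\[
\|v^\pm\|^2=|v_b^\pm|^2+e^{\pm2\varphi(z)}|v_f^\pm|^2,\qquad\|v\|^2=\|v^+\|^2+\|v^-\|^2 .
\]
The jump of $\varphi$ compensates the action of $A$, so this norm is continuous across the cuts. We also use the degenerate norm
\[
[v]^2=|v_b|^2+d(z)\,\|v_f\|^2 .
\]

\begin{lemma}\label{l:model}
There is $c>0$ such that
\[
\|Fv^+\|^2-\|v^+\|^2\ge c\,[v^+]^2,\qquad\|v^-\|^2-\|Fv^-\|^2\ge c\,[v^-]^2 .
\]
\end{lemma}

\begin{proof}
The base components are uniformly expanded and contracted. It remains to see that $F$ multiplies the norm on $\cE_f^+$ by at least $1+c\,d(z)$, and divides the norm on $\cE_f^-$ by as much.

Over $R_0$ the factor is $e^{\varphi(fz)-\varphi(z)}$, and
\[
10\bigl(\varphi(fz)-\varphi(z)\bigr)=(\lambda-1)|u|+(1-\lambda^{-1})|s|.
\]
Over $R_1$ the factor is at least $\lambda e^{-1/4}>1$. In the continuous model, $\varphi$ increases along the flow at a rate comparable to $d$, and $d$ changes by a bounded factor in unit time.
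\end{proof}

\section{Rigid tori}\label{s:rigid}

By a \emph{perturbation} of the discrete model we mean a symplectic diffeomorphism $g$ which is $C^{r_0}$ close to $f$. Here $r_0$ is a large integer, fixed in Proposition \ref{p:normal}.

A perturbation of the continuous model is given by a Hamiltonian which is $C^{r_0}$ close to $H$. Its zero level in a thin tubular neighborhood $W$ of $Y$ is a graph over $Y$, and we identify the two. We obtain a vector field $X'$ on $Y$, close to $X$. It spans the kernel of a closed $2$-form which is close and cohomologous to $\omega|_Y$. We denote its time one map by $g$.

\subsection{The KAM theorem on tori}

We use the normal form theorem of Arnold and Moser, in finite differentiability \cite{Mo,Z}; see also \cite{Y}.

\begin{theorem}\label{t:kam}
There is an integer $r_1$, depending on $\alpha$, with the following properties.
\begin{enumerate}
\item Let $T$ be the translation of $\TT^{2k}$ by $2\pi\alpha$. Every diffeomorphism sufficiently $C^{r_1}$ close to $T$ can be written as $\beta+j\circ T\circ j^{-1}$.
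\item Let $\nu$ be the constant vector field $(1,\alpha)$ on $\TT^{2k+1}$. Every vector field sufficiently $C^{r_1}$ close to $\nu$ can be written as $\beta+j_*\nu$.
\end{enumerate}
In both cases $\beta$ is a small constant vector, and $j$ is a diffeomorphism which tends to the identity in $C^3$ as the perturbation tends to zero.
\end{theorem}

The next two observations are Herman's \cite{He,Y}.

\begin{lemma}\label{l:beta}
If the perturbed system in Theorem \ref{t:kam} has an invariant probability measure with rotation vector $2\pi\alpha$, respectively $\nu$, then $\beta=0$.
\end{lemma}

\begin{proof}
Conjugate by $j$, which does not change rotation vectors. The displacement of the new map, or the new vector field, differs from $2\pi\alpha$, or from $\nu$, by a function whose scalar product with $\beta$ is everywhere at least $|\beta|^2/2$. This function has zero mean for the given measure.
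\end{proof}

\begin{lemma}\label{l:class}
Let $\Omega$ be a closed $2$-form of rank $2k$ on $\TT^{2k+1}$, and let $Z$ be a nowhere vanishing vector field in its kernel. Then $Z$ preserves a smooth probability measure whose rotation vector is a multiple of the Poincar\'e dual of $[\Omega]^k$.
\end{lemma}

\begin{proof}
The volume form $\mu$ defined by $i_Z\mu=\Omega^k$ is invariant. For every closed $1$-form $\xi$ we have $\int\xi(Z)\,\mu=\int\xi\wedge\Omega^k$.
\end{proof}

\subsection{Normal form along the tori}

\begin{proposition}\label{p:normal}
If $r_0$ is large enough, then for every sufficiently small perturbation there is a change of coordinates $\Phi$, which tends to the identity in $C^2$ as the perturbation tends to zero, after which:
\begin{enumerate}
\item $g(N)=N$, and $g$ is a translation on each component of $N$;
\item in the discrete model $g=f$ on $N$, and in the continuous model $X'$ is a positive constant multiple of $X$ on each component of $N$;
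\item $Dg$ preserves $\cE_b$ along $N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $f$ is an isometry on $N$, this set is $l$-normally hyperbolic for every $l$. By the persistence theorem and the $C^l$ section theorem \cite{HPS}, if $r_0$ is large then the perturbation has an invariant manifold $N'$ which is a $C^{r_1+1}$ small graph over $N$. Moreover, the sum $E^u\oplus E^s$ of its strong bundles is $C^2$ close to $\cE_b|_N$. We identify $N'$ with $N$ by projection and compute the rotation vector on it.

In the continuous model, the perturbed $2$-form restricted to a component of $N'$ has rank $2k$ and is cohomologous to $\omega|_N$. By Lemma \ref{l:class}, $X'$ has an invariant measure there whose rotation vector is $b\,X|_N$ for some number $b$. This number is close to $1$. Apply Theorem \ref{t:kam} and Lemma \ref{l:beta} to $\pm X'/(bK)$.

In the discrete model, join $g|_{N'}$ to the identity by an isotopy close to the path of translations. The isotopy identifies the mapping torus of $g|_{N'}$ with $\TT^{2k+1}$, and $\omega$ induces on it a closed $2$-form whose kernel is the suspension flow. The class of this form is determined by $[\omega|_{N'}]=[\sigma]$ and by the areas of the cylinders which loops sweep out under the isotopy. We claim that these areas are the same as for $f$.

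Let $\ell$ be a loop in $N'$ and $\ell_0$ its projection to $N$. The cylinder swept out by $\ell$ is homotopic, relative to its boundary, to the union of four cylinders:
\begin{itemize}
\item[-] a short one from $\ell$ to $\ell_0$;
\item[-] the one swept out by $\ell_0$ under the translations, which ends at $f\ell_0$;
\item[-] the image of the first under $f$, reversed, which goes from $f\ell_0$ to $f\ell$;
\item[-] a short one from $f\ell$ to $g\ell$.
\end{itemize}
The areas of the first and the third cancel. The map $gf^{-1}$ is symplectic and close to the identity on all of $M$. By Stokes' theorem, the area of the short cylinder from a loop to its image under this map depends only on the class of the loop in $H_1(M;\RR)$. So the fourth area is zero by \eqref{e:null}, which proves the claim.

By Lemma \ref{l:class}, $g|_{N'}$ has an invariant measure with rotation vector $2\pi\alpha$. Theorem \ref{t:kam} and Lemma \ref{l:beta} apply again.

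In both cases we have a parametrization $j:N\to N'$, $C^3$ close to the inclusion, which gives (1) and (2). Choose linear isomorphisms $L_w$ from $\cE_b|_w$ onto $(E^u\oplus E^s)_{j(w)}$ which are $C^2$ close to the inclusions. Near $N$ put $\Phi(u,s,w)=j(w)+L_w(u,s)$, and interpolate with the identity by a fixed cutoff function. This gives (3).
\end{proof}

From now on, perturbations are written in these coordinates. Thus $g$ is $C^2$ close to $f$, and $X'$ is $C^1$ close to $X$. In the discrete model put $F'=Dg$. In the continuous model define $F':\cE\to\cE$ and a linear form $a$ by
\[
Dg\,v=F'v+a(v)X'\qquad(v\in\cE).
\]
Along $N$, the map $Dg$ preserves $\cE_b$ and is the identity on $\cE_f$. Hence the $C^1$ form $a$ vanishes along $N$, and
\begin{equation}\label{e:shear}
|a(v)|\le C\,d(z)\,\|v\|\qquad(v\in\cE_z).
\end{equation}

\section{Invariant cones and absence of domination}\label{s:cones}

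\subsection{Persistence of the cones}

For $\frac14\le\mu\le4$ let $Q_\mu(v)=\|v^+\|^2-\mu\|v^-\|^2$. Define
\[
\cC^+=\{Q_4\ge0\}=\{\|v^-\|\le\tfrac12\|v^+\|\},\qquad
\cC^-=\{Q_{1/4}\le0\}=\{\|v^+\|\le\tfrac12\|v^-\|\}.
\]
On these cones $|Q_1(v)|$ is comparable to $\|v\|^2$.

\begin{proposition}\label{p:cones}
There is $c>0$ such that every sufficiently small perturbation satisfies
\begin{equation}\label{e:main}
Q_\mu(F'v)-Q_\mu(v)\ge c\,d(z)\,\|v\|^2\qquad(v\in\cE_z,\ \tfrac14\le\mu\le4).
\end{equation}
In particular, $\cC^+$ is forward invariant, $\cC^-$ is backward invariant, and
\begin{align}
Q_1(F'v)&\ge(1+c\,d(z))\,Q_1(v)&&\text{if }v\in\cC^+,\label{e:expand}\\
|Q_1(F'v)|&\le(1-c\,d(z))\,|Q_1(v)|&&\text{if }F'v\in\cC^-.\label{e:contract}
\end{align}
\end{proposition}

\begin{proof}
By Lemma \ref{l:model}, $Q_\mu(Fv)-Q_\mu(v)\ge c[v]^2$. Also $[v]^2\ge c\,d(z)\|v\|^2$. It is therefore enough to show that
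\begin{equation}\label{e:error}
|Q_\mu(F'v)-Q_\mu(Fv)|=O(\eps)\,[v]^2,
\end{equation}
where $\eps\to0$ with the size of the perturbation. Outside a fixed neighborhood of $N$, $[\,\cdot\,]$ is equivalent to $\|\cdot\|$, and \eqref{e:error} follows by continuity.

Near $N$, trivialize $\cE_b$ by $(du,ds)$ and $\cE_f$ by $dy$, and write $F$ and $F'$ as block matrices. Their difference is $C^1$ small. By Proposition \ref{p:normal}, all its blocks vanish on $N$, except the one from $\cE_b$ to $\cE_b$. Writing $d=d(z)$, we get
\[
(F'v)_b=(Fv)_b+O\bigl(\eps|v_b|+\eps d\,|v_f|\bigr),\qquad
(F'v)_f=v_f+O\bigl(\eps d\,\|v\|\bigr),
\]
while $(Fv)_f=v_f$. Likewise, the $(u,s)$-components of $g-f$ are $C^1$ small and vanish on $N$. Since $\varphi$ is a Lipschitz function of $(u,s)$, it follows that
\[
\varphi(gz)=\varphi(fz)+O(\eps d).
\]
The fiber part of $Q_\mu$ therefore contributes $O(\eps d)\|v\|^2$ to \eqref{e:error}. The base part has uniformly continuous coefficients, so it contributes $O(\eps)(|v_b|^2+d\|v\|^2)$. Both are $O(\eps)[v]^2$.

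The remaining assertions follow from \eqref{e:main} with $\mu=4,\frac14,1$.
\end{proof}

\begin{corollary}\label{c:hyp}
Every ergodic invariant measure which is not carried by $N$ has $k+1$ positive and $k+1$ negative Lyapunov exponents on $\cE$. All periodic orbits are hyperbolic.
\end{corollary}

\begin{proof}
For such a measure, $d$ has positive integral. By \eqref{e:expand} and the ergodic theorem, at almost every point all non-zero vectors of $\cE^+$ grow exponentially. So there are at least $k+1$ positive exponents. The negative ones are obtained from \eqref{e:contract} by iterating $\cE^-$ backwards. Finally, $N$ contains no periodic orbit, by Proposition \ref{p:normal}(2).
\end{proof}

\subsection{Absence of domination}

\begin{proposition}\label{p:nodom}
Let $r_0\le r\le\infty$. Every $C^r$ neighborhood of either model contains a non-empty open set of systems for which $N\cup P$ has no dominated splitting. Here $P$ denotes the continuation of the distinguished periodic orbit.
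\end{proposition}

\begin{proof}
In both models, the return derivative of $P$ is a scalar on its unstable space, which is Lagrangian of dimension $k+1\ge2$. A $C^\infty$ small Hamiltonian perturbation, supported near one point of $P$, can keep this orbit and compose the return derivative with any symplectic map close to the identity. Choose this map to preserve the stable and unstable spaces. Let it act as a small rotation times a small dilation on a plane in the unstable space, and as the identity on a complement of that plane. Then the two eigenvalues of largest modulus form a non-real conjugate pair, and all others have strictly smaller modulus. This condition is open. By symplectic symmetry, the two smallest eigenvalues also have equal moduli.

A dominated splitting of index $i$ forces a gap between the $i$-th and the $(i+1)$-th Lyapunov exponents of every ergodic measure. On $N$, the cocycle $F'$ is hyperbolic on $\cE_b$ and is the identity on $\cE_f$. So there is one positive exponent, one negative exponent, and a zero exponent of multiplicity $2k$. Hence $i=1$ or $i=2k+1$. The orbit $P$ excludes both values.
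\end{proof}

\section{Proof of main theorems}\label{s:proofs}

\subsection{Theorem \ref{thmA}: robustly mixing sets}

Take the discrete model with $k=n-1$. Let $\cU$ be an open set given by Proposition \ref{p:nodom}, inside a sufficiently small neighborhood of $f$, and fix $g\in\cU$. The maximal invariant set of $g$ in a slightly enlarged $V$ lies in a fixed compact subset of the interior of $V$. So we may work in the coordinates of Proposition \ref{p:normal}. Items (3) and (4) are Corollary \ref{c:hyp} and Proposition \ref{p:nodom}. The main step is the density of homoclinic points.

Lift to $D=[-1,1]^2\times\RR^{2k}$, with coordinates $z^+=(u,y^+)$ and $z^-=(s,y^-)$. The two branches of $g$ lift to maps $g_0,g_1$ which are uniformly $C^1$ close to the affine maps \eqref{e:f}.

A \emph{$u$-graph} is a $C^1$ graph in $D$ over the whole domain $[-1,1]\times\RR^k$ of $z^+$, tangent to $\cC^+$. An \emph{$s$-graph} is a $C^1$ graph in $D$ over the whole domain of $z^-$, tangent to $\cC^-$. As $|\varphi|\le\frac1{10}$ on $D$, all these graphs have Euclidean slope less than $\frac23$. We use three facts.

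\begin{itemize}
\item[(a)] A $u$-graph and an $s$-graph meet in exactly one point, and they do so transversally. The distance from any $z\in D$ to this point is at most $C$ times the sum of the distances from $z$ to the two graphs. This follows from the contraction principle.

\item[(b)] The part in $D$ of the image of a $u$-graph under $g_i$ is a $u$-graph. The part over $R_i$ of the preimage of an $s$-graph is an $s$-graph. Indeed, the tangent planes remain in the cones by Proposition \ref{p:cones}. The induced map on $z^+$, or on $z^-$, is a uniformly $C^1$ small perturbation of an affine isomorphism which covers the required domain with room to spare.

\item[(c)] The map $g_1$ is uniformly close to a hyperbolic affine map. So the unstable manifold of the lift of $P$ contains a $u$-graph, all of whose backward iterates lie over $R_1$. Its translates by the lattice $2\pi\ZZ^{2k}$ pass within a bounded distance of every point of $D$. The same holds for the stable manifold.
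\end{itemize}

Call a $u$-graph \emph{good} if its points project to points of $W^u(P)$ whose backward iterates all lie in $V$. By (b), the image of a good $u$-graph is good. Good $s$-graphs are defined symmetrically.

\begin{lemma}\label{l:good}
Every lift $z$ of a point of $\Gamma_g$ is a limit of points of good $u$-graphs, and also of points of good $s$-graphs.
\end{lemma}

\begin{proof}
We prove the first assertion; the second is symmetric.

\emph{Step 1.} Let $z\in D$ be any point whose backward iterates $z_{-m}$, $m\ge1$, lie over $R_0\cup R_1$, and infinitely many of them over $R_1$. Let $S_0$ be the flat $s$-graph through $z$. Pulling it back along the orbit by (b), we get $s$-graphs $S_{-m}$ through $z_{-m}$.

By (a) and (c), $S_{-m}$ meets a good $u$-graph at a point which is joined to $z_{-m}$ by a curve of length at most $C$ in $S_{-m}$. The first $m$ images of this curve lie in the graphs $S_{-j}$, so they are tangent to $\cC^-$. Over $R_1$ the function $d$ is bounded away from zero. By \eqref{e:contract}, the length of the $m$-th image tends to zero as $m\to\infty$. This image joins $z$ to a point of a good $u$-graph.

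\emph{Step 2.} Let $z$ lift a point of $\Gamma_g$ with only finitely many backward iterates over $R_1$. We show that $z$ is a limit of points considered in Step 1. As $\Gamma_g$ lies in the interior of $V$, we may replace $z$ by a backward iterate and assume that all its backward iterates lie over $R_0$.

Then $z$ lies on the lift of the local unstable manifold of $N$. This manifold is a graph $s=w(u,y)$, which is $C^1$ close to $s=0$. The map $g_0^{-1}$ multiplies the function $s-w$ by a factor close to $\lambda$.

Take an arbitrarily short segment from $z$ in the direction of increasing $s$. Apply $g_0^{-1}$ repeatedly, each time keeping the initial subarc which stays in $D$. Eventually we get an arc from the graph $s=w$ to $\{s=1\}$. This arc crosses the image of the branch $g_1$ from bottom to top. So it has a subarc whose preimage under $g_1$ lies over $R_1$ and joins $\{s=-1\}$ to $\{s=1\}$. The same applies to this preimage, and so on. The intersection of the resulting nested subarcs contains a point whose backward iterates all lie over $R_1$. This gives a point of the initial segment to which Step 1 applies.
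\end{proof}

By Lemma \ref{l:good} and (a), every point of $\Gamma_g$ is a limit of transverse homoclinic points of $P$ whose orbits lie in $V$.

Let $z,z'$ be two such homoclinic points. Their orbits, together with $P$, form a compact hyperbolic set in the interior of $V$. Consider a pseudo-orbit which follows the orbit of $z$, remains at the fixed point $P$ for any prescribed time, and then follows the orbit of $z'$. By the shadowing lemma, for every large $m$ there is a point of $\Gamma_g$ close to $z$ whose $m$-th iterate is close to $z'$. This proves (2).

Finally, $g\mapsto\Gamma_g$ is upper semicontinuous because $\Gamma_g$ is the maximal invariant set of a compact set. It is lower semicontinuous because the transverse homoclinic points above are dense and persist under perturbation. This proves (1) and completes the proof of Theorem \ref{thmA}.\qed

\subsection{Theorem \ref{thmB}: robustly mixing energy surfaces}

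Take the continuous model with $k=n-2$. Let $\cH$ be an open set given by Proposition \ref{p:nodom}, inside a sufficiently small neighborhood of the model. Item (3) is that proposition. Item (2) follows from Corollary \ref{c:hyp}, because $N$ has Liouville measure zero. It remains to prove (1). Fix a Hamiltonian in $\cH$ and denote its flow on $Y$ by $\phi^t$.

We use the following results of Pesin \cite{Pe,BP}, for a $C^2$ flow preserving a smooth measure with non-zero exponents transverse to the flow.
\begin{itemize}
\item[-] Almost every point is \emph{regular}. Such a point has immersed strong stable and unstable manifolds $W^{ss}(z)$ and $W^{uu}(z)$, whose tangent vectors tend to zero in the future and in the past, respectively. Its orbit returns infinitely often, in both directions, to a Pesin block, on which the local manifolds have a uniform size.
\item[-] These laminations are absolutely continuous.
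\item[-] If the flow is ergodic and has no non-constant measurable eigenfunction, then it is Bernoulli.
\end{itemize}

We first show that the invariant manifolds have a uniform size at all regular points.

\begin{lemma}\label{l:stable}
Let $\xi=v+bX'$, with $v\in\cE$, be a tangent vector such that $Dg^m\xi\to0$ as $m\to+\infty$. Then $v\in\cC^-$, $|b|\le C\|v\|$, and $|Dg^m\xi|\le C|\xi|$ for all $m\ge0$. The constant does not depend on $\xi$. The symmetric statement holds for $m\to-\infty$.
\end{lemma}

\begin{proof}
Let $v_m=F'^mv$, and let $d_m$ be the value of $d$ at its base point. The sequence $Q_{1/4}(v_m)$ is non-decreasing by \eqref{e:main} and tends to zero. Hence all $v_m$ lie in $\cC^-$.

Put $q_m=|Q_1(v_m)|^{1/2}$, which is comparable to $\|v_m\|$. By \eqref{e:contract}, $q_m-q_{m+1}\ge c\,d_mq_m$. Therefore
\[
\|v_m\|\le C\|v\|,\qquad\sum_{m\ge0}d_m\|v_m\|\le C\|v\|.
\]
The coefficient of $X'$ in $Dg^m\xi$ is $b+\sum_{j<m}a(v_j)$, and it tends to zero. By \eqref{e:shear}, it is bounded by $C\|v\|$ for every $m\ge0$.
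\end{proof}

\begin{lemma}\label{l:complete}
If $z$ is regular, then $W^{ss}(z)$ and $W^{uu}(z)$ are complete for their induced Riemannian metrics.
\end{lemma}

\begin{proof}
Let $\gamma:[0,1)\to W^{ss}(z)$ be a $C^1$ curve of finite length starting at $z$. By Lemma \ref{l:stable} and dominated convergence, the length of $g^m\gamma$ tends to zero. Choose a large time $m$ at which $g^mz$ lies in a fixed Pesin block. Then $g^m\gamma$ stays in a compact part of the local stable manifold of $g^mz$. So $\gamma$ has a limit in $W^{ss}(z)$. The unstable case is symmetric.
\end{proof}

The bundles $\cE^\pm$ and their norms are continuous on the compact manifold $Y$. Work in a small flow box, whose transversal is identified with $\cE^+\times\cE^-$ at its center. By Lemma \ref{l:stable}, the projection of a strong stable manifold to $\cE^-$ is a local diffeomorphism whose inverse has bounded derivative. By Lemma \ref{l:complete}, segments can be lifted through this projection. Hence $W^{ss}(z)$ contains a graph of uniform size over $\cE^-$ centered at $z$. Its $\cE^+$-component has slope at most $\frac23$, and its time component has slope at most $C$. The same holds for $W^{uu}(z)$, with $\cE^+$ and $\cE^-$ exchanged.

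Projecting along the flow and using the contraction principle, we obtain a uniform local product structure:

\begin{itemize}
\item[$(*)$] There is $\delta_0>0$ such that, if two regular points $w,z'$ are at distance $\delta<\delta_0$, then $W^{ss}(w)$ meets $\bigcup_{|t|\le C\delta}\phi^tW^{uu}(z')$ transversally, at a point of the two local manifolds.
\end{itemize}

We now apply the Hopf argument to invariant functions and eigenfunctions at the same time. Let $\kappa\in\RR$. Let $\psi$ be the orthogonal projection of a continuous function $\psi_0$ onto the space
\[
\{\psi\in L^2:\psi\circ\phi^t=e^{i\kappa t}\psi\text{ for all }t\}.
\]
Such projections are dense in this space. The function $\psi$ is bounded, and it is the almost everywhere limit of
\[
\frac1T\int_0^Te^{-i\kappa t}\,\psi_0\circ\phi^t\,dt
\]
both as $T\to+\infty$ and as $T\to-\infty$. Let $Y'$ be the invariant set of regular points where the two limits exist and agree. It has full measure. The function $\psi$ takes equal values at any two points of $Y'$ on the same strong stable or strong unstable manifold.

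Let $Y''\subset Y'$ be the set of points $z$ such that almost every point of $W^{uu}(z)$ lies in $Y'$. By absolute continuity, $Y''$ also has full measure.

Take $z,z'\in Y''$ at a small distance $\delta$. Let $\Delta$ be the disc of radius $\delta$ around $z$ in its weak unstable manifold. By $(*)$, strong stable holonomy maps $\Delta\cap Y'$ into the local weak unstable manifold of $z'$. This holonomy is absolutely continuous, because on each of countably many pieces a forward iterate reduces it to a holonomy along the local manifolds of a Pesin block. So some point $w\in\Delta\cap Y'$ is mapped to a point $w'\in Y'$. We have
\[
\psi(w)=\psi(w'),\qquad\psi(w)=e^{i\kappa t}\psi(z),\qquad\psi(w')=e^{i\kappa t'}\psi(z'),
\]
where $|t|,|t'|\le C\delta$. Therefore
\begin{equation}\label{e:hopf}
|\psi(z)-\psi(z')|\le C\,|\kappa|\,\|\psi\|_\infty\,\mathrm{dist}(z,z')
\end{equation}
for all $z,z'\in Y''$ closer than a fixed constant.

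For $\kappa=0$, \eqref{e:hopf} and the connectedness of $Y$ show that $\psi$ is constant. So the flow is ergodic.

Suppose that $\kappa\ne0$ and $\psi\ne0$. By ergodicity we may assume $|\psi|=1$. By \eqref{e:hopf}, $\psi$ extends to a continuous map from $Y$ to the circle, and $\psi\circ\phi^t=e^{i\kappa t}\psi$ holds everywhere. This map defines a class in $H^1(Y;\RR)$ which takes the value $\kappa$ on the asymptotic cycle of every orbit. But by \eqref{e:opposite} and Proposition \ref{p:normal}(2), the asymptotic cycles of the orbits in $N_+$ and in $N_-$ are negative multiples of each other. This is a contradiction.

Hence the flow is ergodic and has no non-constant eigenfunction, so it is Bernoulli. As the Liouville measure has full support, the flow is topologically mixing. This completes the proof of Theorem \ref{thmB}.\qed

\section{Some remarks and open problems}\label{s:remarks}

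\subsection{Comparison with the $C^1$ theory}

A $C^1$ generic symplectic diffeomorphism is Anosov or has non-hyperbolic periodic points \cite{Ne}. At almost every point, its Oseledets splitting is trivial or dominated along the orbit \cite{Bo}. The analogues of both alternatives fail throughout the open set of Theorem \ref{thmB}. Those flows are not Anosov, yet all their closed orbits are hyperbolic. Almost every orbit is dense and has non-zero exponents, yet there is no domination. Herman's flows violate the first alternative by having no closed orbits at all. Ours have closed orbits and positive entropy.

\subsection{Transitivity on the whole manifold}

By \eqref{e:opposite}, the flows of Theorem \ref{thmB} have no global cross section. So they do not produce a diffeomorphism of a closed manifold, and the following question remains.

\begin{problem}
Is there a symplectic diffeomorphism of a closed manifold which is $C^r$ robustly transitive on the whole manifold and has no dominated splitting?
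\end{problem}

\subsection{Exact forms and low regularity}

The rotation vector on $N$ is determined by the periods of $\omega$ through Lemma \ref{l:class}. This mechanism is not available on exact symplectic manifolds, such as $\RR^{2n}$ and cotangent bundles, nor for Reeb flows. The requirement that $r$ be large comes from Theorem \ref{t:kam}.

\begin{problem}
Do isolated robustly mixing sets have a dominated splitting when the symplectic form is exact? Do they have one, for an arbitrary symplectic form, when they are robust in the $C^2$ topology?
\end{problem}

\begin{thebibliography}{BDP}

\bibitem[ACS]{ACS} M. Andersson, P. D. Carrasco, R. Saghin, Non-uniformly hyperbolic endomorphisms, preprint (2022).

\bibitem[AP]{AP} A. Arroyo, E. R. Pujals, $C^k$-robust transitivity for surfaces with boundary, preprint (2009).

\bibitem[Ba]{Ba} T. Barbot, Generalizations of the Bonatti--Langevin example of Anosov flow and their classification up to topological equivalence, \emph{Comm. Anal. Geom.} \textbf{6} (1998), 749--798.

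\bibitem[BP]{BP} L. Barreira, Ya. Pesin, \emph{Nonuniform hyperbolicity}, Cambridge University Press, 2007.

\bibitem[BC]{BC} P. Berger, P. D. Carrasco, Non-uniformly hyperbolic diffeomorphisms derived from the standard map, \emph{Comm. Math. Phys.} \textbf{329} (2014), 239--262.

\bibitem[Bo]{Bo} J. Bochi, $C^1$-generic symplectic diffeomorphisms: partial hyperbolicity and zero centre Lyapunov exponents, \emph{J. Inst. Math. Jussieu} \textbf{9} (2010), 49--93.

\bibitem[BFP]{BFP} J. Bochi, B. Fayad, E. R. Pujals, A remark on conservative diffeomorphisms, \emph{C. R. Math. Acad. Sci. Paris} \textbf{342} (2006), 763--766.

\bibitem[BD]{BD} C. Bonatti, L. J. D\'iaz, Persistent nonhyperbolic transitive diffeomorphisms, \emph{Ann. of Math.} \textbf{143} (1996), 357--396.

\bibitem[BDP]{BDP} C. Bonatti, L. J. D\'iaz, E. R. Pujals, A $C^1$-generic dichotomy for diffeomorphisms: weak forms of hyperbolicity or infinitely many sinks or sources, \emph{Ann. of Math.} \textbf{158} (2003), 355--418.

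\bibitem[BL]{BL} C. Bonatti, R. Langevin, Un exemple de flot d'Anosov transitif transverse \`a un tore et non conjugu\'e \`a une suspension, \emph{Ergodic Theory Dynam. Systems} \textbf{14} (1994), 633--643.

\bibitem[DPU]{DPU} L. J. D\'iaz, E. R. Pujals, R. Ures, Partial hyperbolicity and robust transitivity, \emph{Acta Math.} \textbf{183} (1999), 1--43.

\bibitem[He]{He} M. R. Herman, Exemples de flots hamiltoniens dont aucune perturbation en topologie $C^\infty$ n'a d'orbites p\'eriodiques sur un ouvert de surfaces d'\'energies, \emph{C. R. Acad. Sci. Paris S\'er. I} \textbf{312} (1991), 989--994.

\bibitem[HPS]{HPS} M. Hirsch, C. Pugh, M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[HT]{HT} V. Horita, A. Tahzibi, Partial hyperbolicity for symplectic diffeomorphisms, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{23} (2006), 641--661.

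\bibitem[KB]{KB} A. Katok, with K. Burns, Infinitesimal Lyapunov functions, invariant cone families and stochastic properties of smooth dynamical systems, \emph{Ergodic Theory Dynam. Systems} \textbf{14} (1994), 757--785.

\bibitem[Le]{Le} J. Lewowicz, Lyapunov functions and topological stability, \emph{J. Differential Equations} \textbf{38} (1980), 192--209.

\bibitem[Mo]{Mo} J. Moser, A rapidly convergent iteration method and non-linear differential equations II, \emph{Ann. Scuola Norm. Sup. Pisa} \textbf{20} (1966), 499--535.

\bibitem[NP]{NP} M. Nassiri, E. R. Pujals, Robust transitivity in Hamiltonian dynamics, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{45} (2012), 191--239; arXiv:1108.6012.

\bibitem[Ne]{Ne} S. Newhouse, Quasi-elliptic periodic points in conservative dynamical systems, \emph{Amer. J. Math.} \textbf{99} (1977), 1061--1087.

\bibitem[O]{O} D. Obata, On the stable ergodicity of Berger--Carrasco's example, \emph{Ergodic Theory Dynam. Systems} \textbf{40} (2020), 1008--1056.

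\bibitem[Pa1]{Pa1} J. Paradela, Robustly transitive behavior in symplectic dynamics, arXiv:2605.15922.

\bibitem[Pa2]{Pa2} J. Paradela, Non-local ergodic measures in symplectic dynamics, arXiv:2611.27429.

\bibitem[Pe]{Pe} Ya. B. Pesin, Characteristic Lyapunov exponents and smooth ergodic theory, \emph{Russian Math. Surveys} \textbf{32} (1977), no. 4, 55--114.

\bibitem[RH]{RH} F. Rodriguez Hertz, Stable ergodicity of certain linear automorphisms of the torus, \emph{Ann. of Math.} \textbf{162} (2005), 65--107.

\bibitem[SX]{SX} R. Saghin, Z. Xia, Partial hyperbolicity or dense elliptic periodic points for $C^1$-generic symplectic diffeomorphisms, \emph{Trans. Amer. Math. Soc.} \textbf{358} (2006), 5119--5138.

\bibitem[Se]{Se} J. F. Selgrade, Isolated invariant sets for flows on vector bundles, \emph{Trans. Amer. Math. Soc.} \textbf{203} (1975), 359--390.

\bibitem[W]{W} M. Wojtkowski, Invariant families of cones and Lyapunov exponents, \emph{Ergodic Theory Dynam. Systems} \textbf{5} (1985), 145--161.

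\bibitem[Y]{Y} J.-C. Yoccoz, Travaux de Herman sur les tores invariants, S\'eminaire Bourbaki, Exp. 754, \emph{Ast\'erisque} \textbf{206} (1992), 311--344.

\bibitem[Z]{Z} E. Zehnder, Generalized implicit function theorems with applications to some small divisor problems I, II, \emph{Comm. Pure Appl. Math.} \textbf{28} (1975), 91--140; \textbf{29} (1976), 49--111.

\end{thebibliography}

\end{document}
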